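\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\P{\mathbb P}\def\E{\mathbb E}
\def\EC{\mathcal E}\def\UC{\mathcal U}\def\GC{\mathcal G}\def\NC{\mathcal N}
\DeclareMathOperator{\var}{Var}

\begin{document}
\title[Upper bounds for two-dimensional random surfaces]{Logarithmic upper bounds for two-dimensional random surfaces with arbitrary even potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mi\l o\'s and Peled showed that random surfaces on the two-dimensional discrete torus have at least logarithmic variance, and asked for a matching upper bound. We prove this bound, uniformly in the size of the torus, for every even measurable potential for which a single increment has bounded variance. This condition is necessary, and it holds whenever $e^{-U}$ has a finite second moment. No convexity, monotonicity or smoothness is assumed. When $e^{-U}$ has Gaussian tails, for instance when it has bounded support, we also obtain Gaussian tail bounds and show that the expected maximum is at most logarithmic. The main tool is an entropy inequality, obtained by reflecting a triangle in its sides, which forces a polynomial decay of mutual information in every state of nearly optimal free energy.
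\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with upper bounds on the fluctuations of two-dimensional random surfaces. Let $n\ge2$ and $N:=2n$, and let $\T_n^2=(\Z/N\Z)^2$ be the discrete torus, with vertices represented in $\{-n+1,\ldots,n\}^2$. By a \emph{potential} we mean an even measurable function $U:\R\to(-\infty,\infty]$ with
\begin{equation}\label{eq:U}
\inf U>-\infty\qquad\text{and}\qquad 0<\int e^{-U(x)}dx<\infty .
\end{equation}
The random surface $\varphi$ is sampled from the probability measure
\begin{equation}
d\mu_n(\varphi):=\frac1{Z_n}\exp\Big(-\sum_{\{v,v'\}\in E(\T_n^2)}U(\varphi_v-\varphi_{v'})\Big)\,\delta_0(d\varphi_0)\prod_{v\ne0}d\varphi_v .
\end{equation}

How large are its fluctuations? Mi\l o\'s and Peled \cite[Theorem 1.1]{MP} considered potentials such that
\begin{equation}\label{eq:smooth}
U\in C^2(\R),\quad\text{or}\quad U\in C^2((-K,K))\text{ and }U=\infty\text{ outside }[-K,K].
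\end{equation}
They proved that $\var(\varphi_v)\ge c\log(1+\|v\|_1)$ when $\|v\|_1\ge(\log n)^2$. They also gave a small ball estimate, a Gaussian lower bound on the tails of $\varphi_v$, and a lower bound of order $\log n$ on the maximum. The first open question of \cite[Section 6]{MP} asks for a matching upper bound on the variance, possibly for all potentials satisfying \eqref{eq:smooth} and beyond.

Upper bounds have so far required a structural assumption. Brascamp, Lieb and Lebowitz \cite{BLL} treated uniformly convex potentials, and certain potentials which reduce to these by decimation. On the torus, Magazinov and Peled \cite{MaP} treated convex $U$ with $U''>0$ almost everywhere, and Dario \cite{Dar} treated a class of degenerate convex potentials. Without convexity there are perturbative results, such as \cite{CD}, and results for potentials which increase on $[0,\infty)$. Among the latter, Sellke \cite{Sel} proved tightness on the scale $\sqrt{\log n}$, with zero boundary values, when $U'(x)\ge\min(\varepsilon x,(1+\varepsilon)/x)$. Buchholz, Cotar and Schweiger \cite{BCS} proved Brascamp--Lieb inequalities when $U'(x)\ge\varepsilon x$. A Gaussian scaling limit for uniform Lipschitz functions on the triangular lattice is given in \cite{OAI}. As far as we know, the upper bound was open for general double-well potentials and for general potentials with hard-core constraints.

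Our main result determines exactly when the upper bound holds. An obviously necessary condition is
\begin{equation}\label{eq:nec}
\sup_{n\ge2}\var_{\mu_n}(\varphi_{(1,0)})<\infty .
\end{equation}

\begin{thm}\label{thm:main}
Let $U$ be a potential and let $\varphi$ be sampled from $\mu_n$. The following hold for all $n\ge2$ and $v\in\T_n^2$, with constants $C,c>0$ depending only on $U$.
\begin{enumerate}
\item[(a)] If \eqref{eq:nec} holds then
\[
\var(\varphi_v)\le C\log(1+\|v\|_1).
\]
Condition \eqref{eq:nec} holds whenever $\int x^2e^{-U(x)}dx<\infty$.
\item[(b)] If $\int e^{\kappa x^2-U(x)}dx<\infty$ for some $\kappa>0$ then, for every $a:\T_n^2\to\R$ and $i\in\{1,2\}$,
\begin{equation}\label{eq:GD}
\E\exp\Big(\sum_z a_z(\varphi_{z+e_i}-\varphi_{z-e_i})\Big)\le\exp\Big(C\sum_za_z^2\Big).
\end{equation}
In addition, for all $t\ge0$,
\[
\P\Big(|\varphi_v|>t\sqrt{\log(1+\|v\|_1)}\Big)\le Ce^{-ct^2},\qquad\text{and}\qquad\E\max_{z}|\varphi_z|\le C\log n .
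\]
\end{enumerate}
\end{thm}

Thus the variance, tail and maximum estimates of \cite{MP} are all sharp up to constants under \eqref{eq:smooth} and the hypothesis of (b). This covers every potential of the second kind in \eqref{eq:smooth} and every polynomial potential. For these potentials $\var(\varphi_{(n,n)})$ and $\E\max_z|\varphi_z|$ are both of order exactly $\log n$. The theorem also applies when several gradient Gibbs states coexist, as in \cite{BK}.

We remark that \eqref{eq:smooth} does not imply \eqref{eq:nec}, so the variance bound is false in the full class of \cite{MP}. Take a smooth potential which vanishes on $[-1,1]$ and within distance $2^{-k}$ of $\pm2^{k^2}$, for all $k\ge1$. Fix $v\neq 0$. With probability $2^{-k(N^2-1)}/Z_n$, the height $\varphi_v$ is within $2^{-k-1}$ of $2^{k^2}$ and all other heights are within $2^{-k-1}$ of $0$. Hence $\var(\varphi_v)=\infty$.

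\subsection{Overview of the proof}

\subsubsection{Reduction to a free energy estimate}
Perturb the model by a field of strength $a$ coupled to the differences $\varphi_{z+e_1}-\varphi_{z-e_1}$, with signs which are constant along each column. Let $F(a)$ be the resulting gain in the free energy of the infinite system. We shall prove that $F(a)\le Ca^2$. Passing to the torus changes the free energy by $O(1/n)$ per site, which in two dimensions is $O(1)$ per column. This is enough to control the two-step transfer operator, and an inequality of Bhatia and Zhan \cite{BZ} then gives \eqref{eq:GD}.

\subsubsection{Decay of information}
The bound on $F$ could fail if the increments were correlated over long distances along columns. We exclude this using reflections in the diagonals. These cannot be used on the torus together with reflections in the axes (see \cite[Section 5.5]{Bis}), but they can be used to build trial measures for the free energy. In this way we show that if a triangle has nearly optimal free energy, then one of its legs knows nearly all that the triangle knows about the distant past. Passing from triangle to triangle, the same is true of a segment and a segment seven times as long. This gives a recursion over scales, which shows that mutual information per unit length decays polynomially.

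The chessboard estimate goes back to \cite{FILS}. Entropy bounds through conditionally independent reflected copies appear in work on Sidorenko's conjecture and graph norms \cite{Sz,CL}. The auxiliary variable in Section \ref{sec:decay} is an instance of the copy construction of Zhang and Yeung \cite{ZY}. Our use of reversibility in Section \ref{sec:lines} is in the spirit of Lyons and Zheng \cite{LZ}.

\subsubsection{Reader's guide}
Section \ref{sec:tools} contains the reflection inequalities. Section \ref{sec:decay} proves the decay of mutual information, and Section \ref{sec:lines} deduces the bound on $F$. Section \ref{sec:proof} returns to the torus and proves Theorem \ref{thm:main}; heavy tails are handled there by replacing heights with local medians. Section \ref{sec:open} lists open questions.

\section{Reflection inequalities and entropy}\label{sec:tools}

We add a constant to $U$ so that $w:=e^{-U}$ has integral $1$, and put $W:=\max(1,\sup w)$. We write $\eta_e$ for the increment of $\varphi$ along an edge $e$, and $\nabla_A$ for the restriction of $\varphi$ to a set $A$ modulo additive constants. Until Section \ref{sec:lines}, all constants depend only on $U$.

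We often use the \emph{tree bound}. In an integral of $\prod_e w(\eta_e)$ over configurations modulo constants, bound the weights outside a spanning tree by $W$, and integrate the increments on the tree independently. The same can be done after contracting disjoint connected subgraphs, each of which then contributes its own integral.

\subsection{Chessboard estimates}
Let $R\subset\Z^2$ be a rectangle, with area $|R|$ and boundary circuit $\partial R$. For a function $f\ge0$ of $\nabla_R$ put $Z_R(f):=\int f\prod_{e\subset R}w(\eta_e)$. Put $Z_R:=Z_R(1)$ and let $\P_R$ be the corresponding probability measure. The weights on one side of $R$ form a probability density. Hence, by Cauchy--Schwarz,
\begin{equation}\label{eq:double}
Z_R(f)^2\le Z_{R\cup R'}(ff'),
\end{equation}
where $R'$ and $f'$ are the mirror images in that side. By the tree bound, $\log Z_R$ is subadditive up to a multiple of the perimeter. So $p:=\lim|R|^{-1}\log Z_R$ exists, and
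\begin{equation}\label{eq:p}
p|R|-C|\partial R|\le\log Z_R\le p|R|,
\end{equation}
where the upper bound follows by iterating \eqref{eq:double}.

Let $f\ge0$ be a function of $\nabla_B$ for a rectangle $B$, called its \emph{block}. Repeated reflections of $B$ in its sides tile the plane and place a copy $\vartheta_tf$ of $f$ on each tile $t$. Define
\[
\|f\|:=\sup_R\Big(e^{-p|R|}Z_R\Big(\prod_{t\subset R}\vartheta_tf\Big)\Big)^{|B|/|R|},
\]
where $R$ ranges over the rectangles made of tiles. This quantity is monotone, homogeneous and invariant under translations and reflections, and $\|1\|=1$.

\begin{lem}\label{lem:chess}
Let $R$ be tiled by translates $B_t$ of a block, and let $f_t\ge0$ have block $B_t$. Then
\[
Z_R\Big(\prod_tf_t\Big)\le e^{p|R|}\prod_t\|f_t\|.
\]
Consequently $\|\prod_tf_t\|\le\prod_t\|f_t\|$, where the product has block $R$. Also $\|\int f_a\,\rho(da)\|\le\int\|f_a\|\,\rho(da)$ for functions with a common block and a positive measure $\rho$.
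\end{lem}
\begin{proof}
Write the left-hand side as $\langle1,K_1\cdots K_k1\rangle$. Here $K_i$ is the non-negative kernel of the $i$th column of tiles, acting on $L^2$ of the product law with density $\prod w$ on a vertical side. Let $A=K_iK_i^*$. For a bounded unit vector $g\ge0$ and $m$ a power of $2$, Cauchy--Schwarz gives
\[
\langle g,Ag\rangle^m\le\langle g,A^mg\rangle\le(\sup g)^2\langle1,A^m1\rangle .
\]
So the operator norm of $K_i$ is at most $\sup_m\langle1,A^m1\rangle^{1/2m}$. Now $\langle1,A^m1\rangle$ is the integral for $2m$ reflected copies of the $i$th column. Applying the same argument to it in the vertical direction proves the first claim. The other two follow by applying the first, after expanding the product, in the definition of $\|\cdot\|$.
\end{proof}

On the torus we use the chessboard estimate in the form given in \cite[Section 3]{MP}. For events $E_t$ depending on the increments in distinct unit squares,
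\begin{equation}\label{eq:toruschess}
\mu_n\Big(\bigcap_tE_t\Big)\le\prod_t\mu_n\big(\text{all $N^2$ reflected copies of $E_t$ occur}\big)^{1/N^2}.
\end{equation}

\begin{lem}\label{lem:Zn}
Let $R=[0,n]^2$ and let $A$ be an event depending on $\nabla_R$. Then $Z_n\,\mu_n(A)\ge e^{pN^2-CN}\P_R(A)^7$. In particular, $Z_n\ge e^{pN^2-CN}$.
\end{lem}
\begin{proof}
Contract the interior of $R$, and use the tree bound and \eqref{eq:p}. This shows that under $\P_R$ the density of $\nabla_{\partial R}$ is at most $e^{Cn}\prod_{e\subset\partial R}w(\eta_e)$. Hence $s_i:=\varphi_{ne_i}-\varphi_0$ has density at most $e^{Cn}w^{*n}w^{*3n}$. Let $\lambda:=e^{-Cn}\P_R(A)/4$ and $\Sigma:=\{w^{*n}\ge\lambda\}$. Then $\Sigma$ has measure at most $1/\lambda$, and $A':=A\cap\{s_1,s_2\in\Sigma\}$ satisfies $\P_R(A')\ge\P_R(A)/2$.

Apply Cauchy--Schwarz in $s_1$ and the increments on the two vertical sides. This gives $Z'\ge\lambda Z_R(1_{A'})^2$, where $Z'$ is the integral over the cylinder $\Z/N\Z\times[0,n]$ restricted to $A'$. Apply it again in $s_2$ and the increments on the two boundary circles, each of which has total weight at most $W$. This gives $Z_n\mu_n(A)\ge\lambda W^{-2}(Z')^2$. Now use \eqref{eq:p}.
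\end{proof}

\emph{From here until the end of Section \ref{sec:transfer} we assume \eqref{eq:nec}.}

\begin{lem}\label{lem:large}
There is a $c_0>0$ with the following property. Let $E$ be the event that $|\eta_e|\ge t$ on each of $k$ given distinct edges. Then $\mu_n(E)\le(Ct^{-c_0})^k$, and $\|1_E\|\le(Ct^{-c_0})^k$ for any block containing these edges.
\end{lem}
\begin{proof}
Let $A:=\{|\varphi_{e_1}-\varphi_0|\ge t\}$ and $\Theta(t):=Z_{[0,1]^2}(1_A)=\int_{|x|\ge t}w\,w^{*3}$. By \eqref{eq:double}, $\Theta(t)^4\le Z_{[0,2]^2}(1_A)$. So Lemma \ref{lem:Zn} with $n=2$ and \eqref{eq:nec} give
\begin{equation}\label{eq:Theta}
\Theta(t)\le Ct^{-1/14}.
\end{equation}
A rectangle or even torus made of $j$ unit squares contains at least $j/4$ vertex-disjoint ones. Contracting these, we see that the integral over the event that all reflected copies of $A$ occur is at most $C^j\Theta(t)^{j/4}$. Finally, at least $k/4$ of the given edges can be assigned to distinct unit squares. Apply Lemma \ref{lem:chess}, or \eqref{eq:toruschess} and Lemma \ref{lem:Zn}.
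\end{proof}

\subsection{States and their entropy}
We write $H$ for differential entropy and $I$ for mutual information. All variables whose entropy is taken have a logarithmic moment, and we use the bound $H(\xi)\le\log2+2\E\log(1+|\xi|)$ for real $\xi$.

Consider a random $\varphi:\Z^2\to\R$, defined modulo constants. For a finite set $A$, let $H(A)$ be the entropy of $(\varphi_a-\varphi_{a_0})_{a\in A\setminus\{a_0\}}$, for any $a_0\in A$. For a non-empty set $B$, let $H(A\mid B)$ be the entropy of $(\varphi_a-\varphi_b)_{a\in A\setminus B}$ given $\nabla_B$, for any $b\in B$. Thus $H(A\mid B)=H(A\cup B)-H(B)$ when $B$ is finite.

A \emph{state} is a translation-invariant law of such a field for which $\E\log(1+|\eta_e|)$, $\E U(\eta_e)$ and $h_0:=\lim|R|^{-1}H(R)$ are finite. It need not be a Gibbs measure. Its \emph{deficit} is
\[
\delta:=p-h_0+\E U(\varphi_{e_1}-\varphi_0)+\E U(\varphi_{e_2}-\varphi_0).
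\]
For large squares $\Lambda$, the relative entropy of the law of $\nabla_\Lambda$ with respect to $\P_\Lambda$ is
\begin{equation}\label{eq:KL}
\log Z_\Lambda-H(\Lambda)+\sum_{e\subset\Lambda}\E U(\eta_e)=\delta|\Lambda|+o(|\Lambda|).
\end{equation}
In particular $\delta\ge0$.

Order $\Z^2$ lexicographically by $\prec$, comparing second coordinates first. Given a period $M$, let $\Lambda_0:=(0,M]^2$ and
\[
\Lambda_-:=\bigcup_{z\prec0}(\Lambda_0+Mz)=\{y\le0\}\cup\{x\le0,\ y\le M\}.
\]
For disjoint $M\Z^2$-periodic sets $A,B$ define the \emph{rate}
\begin{equation}\label{eq:rate}
h(A\mid B):=\lim_{k\to\infty}k^{-2}H\big(A\cap(0,kM]^2\bigm|B\cap(0,kM]^2\big)=H\big(A\cap\Lambda_0\bigm|B\cup(A\cap\Lambda_-)\big),
\end{equation}
and define $h(A)$ by omitting $B$. The second equality follows from the chain rule over cells and martingale convergence, since the terms are bounded above. The analogous formula holds for periodic fields on a strip. Being limits, rates are translation invariant and obey the chain rule and submodularity. They are finite because $h_0$ is.

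\begin{lem}\label{lem:state}
Consider a state with deficit $\delta$, and let $M\ge2$.
\begin{enumerate}
\item[(i)] If $f\ge1$ has block $B$ then $\E\log f\le\delta|B|+\log\|f\|$.
\item[(ii)] Let $R$ be a rectangle with sides of length at most $M$. Let $R^\circ:=R\setminus\partial R$, and let $R^*$ be the complement of $\bigcup_{z\succeq0}(R^\circ+Mz)$. Then $I(\nabla_R;\nabla_{R^*}\mid\nabla_{\partial R})\le\delta M^2$. In particular,
\[
H(A\mid S)\ge H(A\mid\partial R)-\delta M^2\qquad\text{for }A\subset R^\circ,\ \emptyset\ne S\subset R^*.
\]
\item[(iii)] Suppose that $\delta\le1$, that $S$ has a site within distance $4M$ of $v$, and that $S$ has no site $v+Mz$ with $z\succeq0$. Then $|H(v\mid S)|\le C(\log M+\delta M^2)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Tile $\Lambda$ by translates of $B$. Apply the variational formula for relative entropy to the sum of the translates of $\log f$, and use \eqref{eq:KL}, \eqref{eq:p} and Lemma \ref{lem:chess}.

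(ii) Translate so that $R^\circ\subset\Lambda_0$. Under $\P_\Lambda$ the heights in the sets $R^\circ+Mz$ are independent given all other heights, and the law in each depends only on its boundary. So \eqref{eq:KL} is at least the sum of their entropies given their boundaries, minus their joint entropy given all other heights. Divide by the number of translates and use \eqref{eq:rate}. We obtain $\delta M^2\ge H(R^\circ\mid\partial R)-H(R^\circ\mid R^*)$, which is the claim.

(iii) By Lemmas \ref{lem:chess} and \ref{lem:large}, $\|(1+|\eta_e|)^c\|\le C$ for some $c>0$. Apply (i) to $1+M^{-1}(1+|\eta_e|)^c$ and sum over a path of at most $4M$ edges. This gives $c\,\E\log(1+\max_e|\eta_e|)\le\log M+4M\delta+C$, and the upper bound follows. In particular $H(v\mid v')\le C$ for neighbors $v,v'$. Next, $h_0\ge p-2\log W-1$, and $H(A)\ge(\#A-1)h_0$ by the chain rule and \eqref{eq:rate} with period $1$. So $H(v\mid\partial R)\ge8h_0-7C$ for the $2\times2$ square $R$ centered at $v$. The lower bound now follows from (ii).
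\end{proof}

\subsection{Reflecting a triangle}
In this subsection the heights are actual random variables, with finite logarithmic moments, finite $\E U(\eta_e)$ and finite joint entropy. We write $\varphi_A:=(\varphi_v)_{v\in A}$. A \emph{triangle} is one of the two closed halves into which a diagonal cuts a lattice square. For a rectangle or triangle $P$ of area $|P|$, let $\UC(P)$ be the sum of $\E U(\eta_e)$ over the edges of $P$, where edges lying on a side have weight $1/2$. For a random variable $\xi$ put
\[
D(P\mid\xi):=\frac12\sum_{s\text{ side of }P}H(\varphi_s\mid\xi)-H(\varphi_P\mid\xi)+\UC(P)+p|P|.
\]
To \emph{reflect} a random configuration on $P$ in a side $s$ means to adjoin the mirror image of a copy which is conditionally independent given $\varphi_s$. The result has entropy $2H(\varphi_P)-H(\varphi_s)$.

For any random configuration on a square $S$,
\begin{equation}\label{eq:square}
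H(\varphi_S)-\UC(S)-p|S|\le\frac12\sum_{s\text{ side}}H(\varphi_s)-\frac14\sum_{v\text{ corner}}H(\varphi_v).
\end{equation}
To see this, form a row of $k$ squares by reflecting the last square each time. Up to $O(1/k)$, its entropy per square is $H(\varphi_S)$ minus the average entropy of the two vertical sides. Its top side has entropy per square at most that of the top side of $S$ minus the average entropy of the two top corners, up to $O(1/k)$, and likewise at the bottom. Now form $k$ rows in the same way. By Gibbs' inequality and \eqref{eq:p}, the entropy of the result minus its energy is at most $pk^2|S|+O(1)$. Divide by $k^2$ and let $k\to\infty$.

The next lemma is the only place where we reflect a configuration in a diagonal.

\begin{lem}\label{lem:triangle}
Let $T$ be a triangle and $a$ one of its legs. Let $\xi,\xi'$ be random variables with $H(\varphi_T\mid\xi,\xi')>-\infty$. Suppose that $|H(\varphi_v\mid\xi')|$ and $|H(\varphi_v\mid\xi,\xi')|$ are at most $E$ at the three corners $v$ of $T$. Then
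\[
I(\varphi_T;\xi\mid\xi')\le4I(\varphi_a;\xi\mid\xi')+8D(T\mid\xi,\xi')+4E,\qquad D(T\mid\xi,\xi')\ge-E/2 .
\]
\end{lem}
\begin{proof}
Let $b$ be the other leg and $d$ the hypotenuse. Conditionally on $(\xi,\xi')$, reflect $T$ in $b$, and reflect the resulting region in $d$. This gives a larger triangle, whose hypotenuse consists of two copies of $d$ with a common endpoint. Reflect in that hypotenuse. We obtain a square $S$ made of eight copies of $T$, each having the same joint law with $(\xi,\xi')$ as the original. Thus $\UC(S)=8\UC(T)$ and
\[
H(\varphi_S\mid\xi,\xi')\ge8H(\varphi_T\mid\xi,\xi')-4H(\varphi_b\mid\xi,\xi')-4H(\varphi_d\mid\xi,\xi')-E .
\]
Each side of $S$ consists of two copies of $a$. So \eqref{eq:square}, applied conditionally on $\xi'$ alone, gives
\[
H(\varphi_S\mid\xi')-8\UC(T)-8p|T|\le4H(\varphi_a\mid\xi')+3E .
\]
Since $I(\varphi_T;\xi\mid\xi')\le H(\varphi_S\mid\xi')-H(\varphi_S\mid\xi,\xi')$, the first claim follows. The second claim is the first with $(\xi,\xi')$ in place of $\xi'$.
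\end{proof}

\section{Decay of mutual information}\label{sec:decay}

In this section we prove the following estimate.

\begin{thm}\label{thm:decay}
There are $C$ and $\gamma\in(0,1)$, depending only on $U$, such that every state with deficit $\delta\le1$ satisfies
\[
I\big(\nabla_{[0,\ell]^2};\nabla_{\{y\le-b\}}\big)\le C\ell\,(b^{-\gamma}+\delta\ell)\qquad\text{for all integers }8\le b\le\ell .
\]
\end{thm}

Fix such a state. Let $\GC_L$ be the grid of sites having a coordinate divisible by $L$. It consists of the \emph{nodes} $L\Z^2$ and the \emph{links}, which are the segments strictly between adjacent nodes. Let $s_i(L):=H(\{0,e_i,\ldots,Le_i\})$, let $g(L)$ be the rate of $\GC_L$ with period $L$, and put
\[
m(L):=s_1(L)+s_2(L)-g(L).
\]
This measures how far the links are from being independent.

\begin{prop}\label{prop:m}
There is a $\gamma\in(0,1)$ such that $m(L)\le C(L^{1-\gamma}+\delta L^2)$ for $L=8,8^2,8^3,\ldots$
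\end{prop}

\subsection{Conditional independence of the links}
Fix $L\ge8$. We take rates with period $M:=8L$ and put $\EC_0:=\log L+\delta L^2$. By Lemma \ref{lem:state}(iii), nodes are negligible in what follows. Adding a periodic class of nodes to either argument of a rate changes it by $O(\EC_0)$. So does adding a node of $\Lambda_0$ to either argument of the entropies of subsets of $\Lambda_0\cup\Lambda_-$ used below. In particular, a link in direction $i$ has entropy $s_i(L)+O(\EC_0)$ given one endpoint.

Write
\[
8m(L)-m(M)=\Delta_s+\Delta_g,\qquad\Delta_s:=\sum_{i=1,2}\big(8s_i(L)-s_i(M)\big),\qquad\Delta_g:=g(M)-8g(L).
\]
Both terms of $\Delta_s$ are non-negative by subadditivity. For $j\in\Z/8\Z$, let $\mathcal R_j$ be the union of the horizontal links with $y\equiv jL$, and $\mathcal V_j$ the union of the vertical links with $x\equiv jL$, modulo $M$. Up to nodes, each set $\mathcal R_j\cup\mathcal V_i$ is a translate of $\GC_M$. Hence, for every permutation $\sigma$,
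\begin{equation}\label{eq:multi}
0\le\sum_jh(\mathcal R_j\cup\mathcal V_{\sigma(j)})-h(\text{all links})=8\Delta_g+O(\EC_0).
\end{equation}
We may therefore fix $C_1$ so that
\[
\EC:=8m(L)-m(M)+C_1\EC_0\ge\max(\Delta_s,|\Delta_g|,\EC_0).
\]
Our aim is to show that $m(L)\le C\EC$.

By \eqref{eq:multi}, the mutual information rate between $\mathcal R_j\cup\mathcal V_i$ and the remaining links is $O(\EC)$ for all $i,j$. Using this with some $i'\ne i$ shows that the rate between $\mathcal R_j$ and $\mathcal V_i$ is $O(\EC)$. By the chain rule, the rate between $\mathcal R_j$ and all other links is $O(\EC)$. The same holds for $\mathcal V_j$.

For a link $\omega$ in direction $i$ put $\alpha_\omega=\alpha_i:=h(\omega+M\Z^2)$. Let $R_\omega$ be the union of the two $L\times L$ squares containing $\omega$. The circuit $\partial R_\omega$ avoids the family $\mathcal R_j$ or $\mathcal V_j$ to which $\omega$ belongs. So \eqref{eq:rate} and the previous paragraph give $H(\omega\mid\partial R_\omega)\ge\alpha_\omega-O(\EC)$. Now let $\omega\subset\Lambda_0$ and $S\subset(\GC_L\cap\Lambda_0)\setminus\omega$. Then $\Lambda_-\cup S\subset R_\omega^*$, so \eqref{eq:rate} and Lemma \ref{lem:state}(ii) give
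\[
\alpha_\omega\ge H(\omega\mid\Lambda_-\cup S)\ge H(\omega\mid\partial R_\omega)-\delta M^2\ge\alpha_\omega-O(\EC).
\]
Fix the additive constant by $\varphi_0=0$, noting that $0\in\Lambda_-$, and put $\xi:=\varphi_{\Lambda_-}$. We have shown that every union $A$ of links and nodes of $\Lambda_0$ satisfies
\begin{equation}\label{eq:clean}
H(\varphi_A\mid\xi)=\sum_{\omega\subset A}\alpha_\omega+O(\EC).
\end{equation}
Put $\pi_i:=s_i(L)-\alpha_i$. Since $64g(L)\ge H(\GC_L\cap\Lambda_0\mid\Lambda_-)$ by \eqref{eq:rate}, we obtain
\begin{equation}\label{eq:mpi}
m(L)\le\pi_1+\pi_2+O(\EC).
\end{equation}

\subsection{Propagation along a row of squares}
Consider the squares $Q_j:=[jL,(j+1)L]\times[7L,8L]\subset\Lambda_0$ for $1\le j\le7$. The set $\Lambda_-$ and the left and bottom sides of $Q_j$ lie in $\{y\le7L\}\cup\{x\le jL,\,y\le8L\}$. Given the latter set, the rest of $Q_j$ has entropy $L^2h_0$, by \eqref{eq:rate} with period $L$. So \eqref{eq:clean} gives $H(\varphi_{Q_j}\mid\xi)\ge\alpha_1+\alpha_2+L^2h_0-O(\EC)$. Moreover $\UC(Q_j)+pL^2-L^2h_0=\delta L^2$. Using \eqref{eq:clean} for the four sides, we conclude that
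\begin{equation}\label{eq:DQ}
D(Q_j\mid\xi)\le C\EC .
\end{equation}

Let $\omega$ be the bottom link of $Q_1$, and let $B:=\partial R_\omega\subset\Lambda_0$. Sample $\xi'$ from the conditional law of $\varphi_B$ given $(\xi,\varphi_\omega)$, conditionally independently of the field. By \eqref{eq:clean},
\[
I(\xi';\varphi\mid\xi)=I(\varphi_B;\varphi_\omega\mid\xi)=O(\EC).
\]
So \eqref{eq:clean} and \eqref{eq:DQ} remain true with $(\xi,\xi')$ in place of $\xi$. In particular, every node $v\in\Lambda_0$ satisfies
\[
-C\EC\le H(\varphi_v\mid\xi,\xi')\le H(\varphi_v\mid\xi')\le H(\varphi_v)\le C\EC .
\]
Define $J(A):=I(\varphi_A;\xi\mid\xi')$. By the choice of $\xi'$ and Lemma \ref{lem:state}(ii),
\[
J(\omega)=I(\varphi_\omega;\xi\mid\varphi_B)\le H(\omega\mid B)-H(\omega\mid B\cup\Lambda_-)\le\delta M^2 .
\]
Adding the two endpoints of $\omega$ changes $J$ by $O(\EC)$. So $J=O(\EC)$ on the bottom side of $Q_1$.

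Cut $Q_j$ along either diagonal into triangles $T,T'$. By submodularity,
\[
D(T\mid\xi,\xi')+D(T'\mid\xi,\xi')\le D(Q_j\mid\xi,\xi')\le C\EC .
\]
Each term is at least $-C\EC$ by Lemma \ref{lem:triangle}, so each is $O(\EC)$. The same lemma then gives
\[
J(a')\le4J(a)+O(\EC)\qquad\text{for any two adjacent sides $a,a'$ of }Q_j .
\]
We pass from the bottom side of $Q_j$ to its right side, and from there to the bottom side of $Q_{j+1}$. It follows that $J=O(\EC)$ on all seven bottom sides.

Let $A:=[L,8L]\times\{7L\}$ be the union of these sides. Each of its links has entropy $\alpha_1+O(\EC)$ given $\xi'$, so
\[
H(\varphi_A\mid\xi')\le7\alpha_1+O(\EC).
\]
On the other hand,
\[
H(\varphi_A)=H(A)+H(0\mid A)\ge s_1(M)-s_1(L)-O(\EC_0)\ge7s_1(L)-O(\EC).
\]
The circuit $B$ has two horizontal and four vertical links. Hence \eqref{eq:clean} gives
\[
I(\varphi_A;\xi')\le I(\xi,\varphi_\omega;\xi')=H(\varphi_B)-H(\varphi_B\mid\xi,\varphi_\omega)\le2\pi_1+4\pi_2+O(\EC).
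\]
The last three displays yield $7\pi_1\le2\pi_1+4\pi_2+O(\EC)$. Exchanging the coordinates leaves $\EC$ unchanged and yields $7\pi_2\le2\pi_2+4\pi_1+O(\EC)$. Adding the two inequalities gives $\pi_1+\pi_2\le C\EC$.

By \eqref{eq:mpi}, $m(L)\le C_2\EC$ for some $C_2\ge1$. By the definition of $\EC$, this says that
\[
m(8L)\le(8-1/C_2)\,m(L)+C_1(\log L+\delta L^2).
\]
Define $\gamma$ by $8^{1-\gamma}=8-1/C_2$. Since $m(8)\le C$, iteration proves Proposition \ref{prop:m}.\qed

\subsection{Proof of Theorem \ref{thm:decay}}
Let $L$ be the largest power of $8$ with $L\le b$, and let $\ell'\in[\ell,2\ell]$ be a multiple of $L$. Let $A$ and $A'$ be the boundaries of $[0,\ell']^2$ and $[-L,\ell'+L]^2$. Applying Lemma \ref{lem:state}(ii) to both squares, with period $4\ell$, gives
\begin{align*}
I\big(\nabla_{[0,\ell]^2};\nabla_{\{y\le-b\}}\big)&\le I(\nabla_A;\nabla_{A'})+32\delta\ell^2\\
&\le H(A)+H(A')-H(A\cup A')+C\EC_0+32\delta\ell^2 .
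\end{align*}
The term $C\EC_0$ accounts for one height difference between the two circuits.

Order the pieces of $\GC_L$ by taking the cells of side $L$ lexicographically, and in each cell the horizontal link, then the vertical link, then the node. The entropies of these three pieces, each given all earlier pieces, sum to $g(L)$. They are at most $s_1(L)$, $s_2(L)$ and $0$ respectively, up to $C\EC_0$. So each falls short of its bound by at most $m(L)+C\EC_0$. The circuits consist of at most $C\ell/L$ pieces, so the chain rule gives
\[
H(A)+H(A')-H(A\cup A')\le C\frac\ell L\big(m(L)+C\EC_0\big).
\]
Proposition \ref{prop:m} finishes the proof.\qed

\section{Sums along a line}\label{sec:lines}

Fix an integer $r\ge1$. From now on constants may depend also on $r$, except for $\gamma$ and $c_0$. Let $u$ be a function of $\nabla_{\{0,1\}\times[-r,r]}$ which is invariant under $y\mapsto-y$. We consider two cases.
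\begin{itemize}
\item[(G)] $r=1$, $u=\varphi_{e_1}-\varphi_0$, and $\int e^{\kappa x^2}w(x)dx<\infty$ for some $\kappa>0$.
\item[(B)] $|u|\le1$. Constants do not depend on $u$.
\end{itemize}
Let $u^-$ be the mirror image of $u$ under $x\mapsto-x$. Put $X:=u-u^-$, and let $X_z$ be its translate by $z$. With the block $[-1,1]\times[-r,r]$, define
\[
F(a):=\log\|e^{aX}\| .
\]

\begin{thm}\label{thm:F}
In both cases $F(a)\le Ca^2$ for all $a\in\R$. In case \textup{(B)}, if $\|1_{u\ne0}\|\le\theta$ for the block $[-r,r]^2$, then $F(a)\le Ca^2(\theta+a^2)^{\gamma/20}$.
\end{thm}

The function $F$ is even and convex, with $F(0)=0$. In both cases $\|e^{cX^2}\|\le C$. In case (G) this follows from the tree bound, with all horizontal edges in the tree. Hence, by convexity and Lemma \ref{lem:state}(i),
\begin{equation}\label{eq:apriori}
0\le F(a)\le C(|a|+a^2),\qquad\E X^2\le C(1+\delta)\ \text{ in every state}.
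\end{equation}

\subsection{Reversible states}
Let $c_x:=\nabla_{\{x\}\times\Z}$. Call a state \emph{reversible} if, given $c_0$, the field $\nabla_{\{x\ge0\}}$ and the mirror image of $\nabla_{\{x\le0\}}$ are independent and identically distributed. Let $\bar X$ be the ergodic average of $X_{(0,-2rj)}$ over $j\ge0$, define $\bar u$ likewise, and put $\beta:=\E|\bar X|$.

\begin{lem}\label{lem:rev}
For all $a,\varepsilon>0$ there is a reversible state with $F(a)-\varepsilon\le8ra\beta-4r\delta$.
\end{lem}
\begin{proof}
Choose a rectangle $R$ made of $j=|R|/4r$ tiles such that
\[
\log Z_R(e^{aS})\ge p|R|+j(F(a)-\varepsilon),\qquad S:=\sum_{t\subset R}\vartheta_tX .
\]
Translate so that $R=[0,k]\times[0,k']$. Then $S$ is a sum of terms $\pm X_z$ over the centers of the tiles, with signs depending only on the column. Sample $\nabla_R$ from $\P_R$ tilted by $e^{aS}$. The tilting density is in $L^2(\P_R)$, and under $\P_R$ each $\eta_e$ has density at most a multiple of $w\,w^{*3}$. Since $wU^2$ is bounded and \eqref{eq:Theta} holds, the energies and logarithmic moments are finite. Moreover,
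\begin{equation}\label{eq:gibbs}
H(R)-\sum_{e\subset R}\E U(\eta_e)=\log Z_R(e^{aS})-a\E S .
\end{equation}

Reflect repeatedly in the horizontal sides, with copies conditionally independent given the increments on the side. This gives a vertically periodic field on $[0,k]\times\Z$. Choose uniformly one of the $2k$ ordered pairs of adjacent columns, and shift it vertically by a uniform amount within a period. The resulting law on $\{0,1\}\times\Z$ is vertically stationary and symmetric in the two columns. Gluing copies of it as a Markov chain in the horizontal direction gives a stationary reversible field $\nu$.

Let $h^x$ and $h^{x,x+1}$ be the entropy rates, per height $k'$, of one column and of two adjacent columns of the strip. Rates are affine under finite mixtures. So the Markov property and the strip version of \eqref{eq:rate} give
\[
|R|\,h_0(\nu)=\sum_{x=0}^{k-1}\Big(h^{x,x+1}-\tfrac12h^x-\tfrac12h^{x+1}\Big)\ge H(R)-\frac12\sum_{s\text{ side of }R}H(s).
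\]
For the inequality, submodularity bounds the sum below by the rate of the strip minus $\frac12(h^0+h^k)$. The rate of the strip is $H(R)$ minus the average entropy of the horizontal sides, and $h^0,h^k$ are at most the entropies of the vertical sides. The energy per site of $\nu$ is $\UC(R)/|R|$, and $H(s)\le\sum_{e\subset s}\E U(\eta_e)$ because $\int w=1$. So $\nu$ is a state, and $|R|(p-\delta)$ is at least the left-hand side of \eqref{eq:gibbs}. That is,
\[
F(a)-\varepsilon\le a\E S/j-4r\delta .
\]

It remains to show that $\E S/j\le8r\beta$. Let $\psi(c_0):=\E_\nu(\bar u\mid c_0)$. By reversibility and Jensen's inequality, $\E_\nu|\bar u-\psi(c_0)|\le\beta$. For odd $x$, let $\bar u_x$ and $\bar u_x^-$ be the averages of $u$ and $u^-$ over the tile centers in column $x$ of the strip. The random shift places a row of tile centers at height $0$ with probability $1/2r$. Therefore
\[
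\beta\ge\frac1{4kr}\sum_{x\text{ odd}}\Big(\E|\bar u_x-\psi(c_x)|+\E|\bar u_x^--\psi(c_x)|\Big)\ge\frac1{4kr}\sum_{x\text{ odd}}\big|\E(\bar u_x-\bar u_x^-)\big|\ge\frac{\E S}{8rj}.
\]
The last step uses the invariance of $u$ under $y\mapsto-y$.
\end{proof}

\begin{lem}\label{lem:beta}
Consider a reversible state with $\delta\le1$. Let $B\ge1$ and $\bar\delta>\delta$ be such that $F(a)\le Ba^2+\bar\delta$ for all $a$. Then, for every integer $\ell\ge256$,
\[
\beta^2\le C\bar\delta\,\big(\ell\,\E X^2+B\ell^{-\gamma/10}\big).
\]
\end{lem}
\begin{proof}
Let $Y_\ell:=\sum_{j=0}^{\ell-1}X_{(0,2rj)}$. Let $4\le b\le\ell$, let $\zeta$ be a function of $\nabla_{\{y\le-r-2rb\}}$, and let $f$ be odd in its first argument with $f(Y_\ell,\zeta)\in L^2$. We first show that
\begin{equation}\label{eq:odd}
\big(\E f(Y_\ell,\zeta)\big)^2\le C(b^{-\gamma}+\delta\ell)\,\E f(Y_\ell,\zeta)^2 .
\end{equation}
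If $G$ is an odd function of $Y_\ell$ then it is symmetric given $c_0$, so $\E(e^{2G-2G^2}\mid c_0)\le1$. Also $c_{-1}$ and $c_1$ are independent given $c_0$. Applying Cauchy--Schwarz conditionally and then unconditionally, we get
\[
\big|\E\big(g(c_{-1})e^{G-G^2}g'(c_1)\big)\big|\le\|g\|_{L^2}\|g'\|_{L^2}\qquad\text{for all }g,g'.
\]
So the two-step transition operator weighted by $e^{G-G^2}$ is a contraction. Let $(Y^i,\zeta^i)$, $0\le i<r\ell$, be the translates of $(Y_\ell,\zeta)$ by $2ie_1$, and put $f_i:=f(Y^i,\zeta^i)$. By the Markov property, $\exp\sum_i(\lambda f_i-\lambda^2f_i^2)$ has mean at most $1$ under the product of the laws of $(Y^i)_i$ and $(\zeta^i)_i$, for every $\lambda\in\R$. The variables $Y^i$ are determined in a square of side $2r\ell$. The variational formula for relative entropy and Theorem \ref{thm:decay} therefore give
\[
r\ell\,(\lambda\E f_0-\lambda^2\E f_0^2)\le I\big((Y^i)_i;(\zeta^i)_i\big)\le C\ell(b^{-\gamma}+\delta\ell).
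\]
Optimizing over $\lambda$ proves \eqref{eq:odd}.

Next suppose that $\ell^{1+\gamma}\bar\delta\le1$. By Lemma \ref{lem:chess}, $\|e^{aY_\ell}\|\le e^{B\ell a^2+1}$. Averaging over a centered Gaussian $a$ of variance $1/(4B\ell)$ gives $\|e^{Y_\ell^2/(8B\ell)}\|\le4$. Apply Lemma \ref{lem:state}(i) to $1+\ell^{-1}e^{Y_\ell^2/(8B\ell)}$. With $t:=8B\ell\log\ell$, we obtain
\[
\E(Y_\ell^2-t)_+\le8B\ell\,(4r\ell\delta+4/\ell)\le CB\ell^{1-\gamma}.
\]
Let $b:=\lceil\ell^{1/4}\rceil$, and let $\zeta$ be the translate of $Y_\ell$ by $-2r(\ell+b)e_2$. Apply \eqref{eq:odd} to the truncation of $Y_\ell\zeta$ to $[-t,t]$, and use $|Y_\ell\zeta|\le(Y_\ell^2+\zeta^2)/2$ for the remainder. This gives
\[
\E(Y_\ell\zeta)\le C\ell^{-\gamma/8}t+CB\ell^{1-\gamma}\le CB\ell^{1-\gamma/10}.
\]
The sum $Y_\ell+\zeta$ differs from a translate of $Y_{2\ell}$ in $2b$ terms. So, by \eqref{eq:apriori}, $\sigma_\ell:=(\E Y_\ell^2/\ell)^{1/2}$ satisfies
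\begin{equation}\label{eq:sigma}
\sigma_{2\ell}\le\sigma_\ell+C\sqrt B\,\ell^{-\gamma/20}\qquad\text{whenever }\ell\ge256\text{ and }\ell^{1+\gamma}\bar\delta\le1 .
\end{equation}

Finally, given any $\ell\ge256$, let $L$ be the first of $\ell,2\ell,4\ell,\ldots$ with $L^{1+\gamma}\bar\delta>1$. Summing \eqref{eq:sigma} gives $\sigma_L^2\le2\ell\,\E X^2+CB\ell^{-\gamma/10}$. The variable $\zeta:=\operatorname{sign}\bar X$ is determined in every lower half-plane, and $\E(Y_L\zeta)=L\beta$. So \eqref{eq:odd} with $b=L$ gives
\[
\beta^2\le C(L^{-1-\gamma}+\delta)\sigma_L^2\le C\bar\delta\sigma_L^2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:F}}
Fix $\iota>0$. Let $B\ge1$ be minimal such that $F(a)\le Ba^2+\iota$ for all $a$. It is finite by \eqref{eq:apriori}. Take a state from Lemma \ref{lem:rev} and put $\bar\delta:=\delta+\iota$. Then $\beta^2\le C\bar\delta(\ell+B\ell^{-\gamma/10})$ for all $\ell\ge256$. This follows from Lemma \ref{lem:beta} if $\delta\le1$, and from \eqref{eq:apriori} otherwise. Hence
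\[
F(a)-\varepsilon\le\bar\delta+16r^2a^2\beta^2/\bar\delta-4r\delta\le\iota+Ca^2(\ell+B\ell^{-\gamma/10}).
\]
Letting $\varepsilon\to0$ shows that $B\le C\ell+CB\ell^{-\gamma/10}$. Taking $\ell$ to be a large constant bounds $B$ independently of $\iota$. This proves the first claim.

For the second claim we may assume that $a>0$, that $F(a)>0$, and that $\theta+a^2$ is smaller than a suitable constant. Take the state from Lemma \ref{lem:rev} with $\varepsilon=F(a)/2$. Letting $\bar\delta\downarrow\delta$ in the bound on $\beta$ gives $\beta^2\le C\delta$. Since $\delta\le2a\beta$, it follows that $\delta\le Ca^2\le1$. Lemma \ref{lem:state}(i), applied to $1+1_{u\ne0}$ and to its mirror image, gives $\E X^2\le C(\theta+a^2)$. Now Lemma \ref{lem:beta} with $\ell=\lceil(\theta+a^2)^{-1/2}\rceil$ yields $\beta^2\le C\delta(\theta+a^2)^{\gamma/20}$. Maximizing $8ra\beta-4r\delta$ under this constraint proves the claim.\qed

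\section{Proof of main theorem}\label{sec:proof}

In this section expectations are taken under $\mu_n$, and $|\cdot|_2$ is the Euclidean norm.

\subsection{Transfer to the torus}\label{sec:transfer}
We use the following inequality of Bhatia and Zhan \cite{BZ} for Schatten norms. If $A$ is positive semidefinite and $A'$ is skew-adjoint, then
\begin{equation}\label{eq:BZ}
\|A+A'\|_{S_k}^2\le\|A\|_{S_k}^2+2\|A'\|_{S_k}^2,\qquad k\ge2 .
\end{equation}

\begin{prop}\label{prop:torus}
Let $n>r$, let $a:\T_n^2\to\R$, and put $X(a):=\sum_za_zX_z$. In case \textup{(G)}, $\E e^{X(a)}\le e^{C|a|_2^2}$. In case \textup{(B)}, if $\|1_{u\ne0}\|$ and $\mu_n(u\ne0)$ are at most $\theta\le1$, then $\E X(a)^2\le C\theta^{\gamma/160}|a|_2^2$.
\end{prop}
\begin{proof}
Let $f$ be a function of the increments in the columns $-1,0,1$. Integrate $f\prod_ew(\eta_e)$ over the middle column, with the edges inside the two outer columns carrying $\sqrt w$ instead of $w$. The result is a kernel in the increments of the outer columns and in $s:=\varphi_{e_1}-\varphi_{-e_1}$. Let $K_f(q)$ be its Fourier transform in $s$, an operator on $L^2(\R^{N-1})$, and put
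\[
\NC_k(f):=\Big(\frac1{2\pi}\int\|K_f(q)\|_{S_k}^k\,dq\Big)^{1/k}.
\]
The operator $K_1(q)$ is the square of a self-adjoint operator, so it is positive semidefinite. Place functions $f_1,\ldots,f_n$ around the $n$ odd columns. Plancherel's theorem and H\"older's inequality give
\begin{equation}\label{eq:holder}
Z_n\,\E\prod_if_i=\frac1{2\pi}\int\operatorname{Tr}\prod_iK_{f_i}(q)\,dq\le\prod_i\NC_n(f_i),\qquad Z_n=\NC_n(1)^n .
\end{equation}

Let $j:=\lfloor(N-1)/2r\rfloor$ and $\mathcal J:=\{r,3r,\ldots,(2j-1)r\}$. For $b\in\R^{\mathcal J}$ put $Y:=\sum_{y\in\mathcal J}b_yX_{(0,y)}$. We claim that
\begin{equation}\label{eq:crude}
\NC_n(f)\le\exp\Big(C+\frac{C|b|_2^2}n+\sum_yF(b_y)\Big)\NC_n(1)\qquad\text{if }|f|\le e^Y+e^{-Y}.
\end{equation}
For even $k\in[n-1,n+1]$, the quantity $\NC_k(f)^k$ is an integral over the $2k\times N$ torus, with $f$ and its mirror image inserted alternately. Bound it by a sum of $2^k$ integrals with insertions $e^{\pm Y}$. In each of them, integrate out one middle column together with its insertion. This costs a factor $e^{CN+C|b|_2^2}$. In case (B) this is because $|Y|\le N+|b|_2^2$. In case (G), Cauchy--Schwarz bounds the integral at each site, over its two horizontal edges, by $W\int e^{2b_yx}w(x)dx\le Ce^{Cb_y^2}$. Next remove the rows above height $2rj$ and the edges which close the torus vertically. By the tree bound this costs $e^{CN}$. What remains is a rectangle made of tiles, so Lemma \ref{lem:chess} gives
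\[
\NC_k(f)^k\le\exp\Big(2kNp+CN+C|b|_2^2+k\sum_yF(b_y)\Big).
\]
For odd $n$ use $\NC_n^{2n}\le\NC_{n-1}^{n-1}\NC_{n+1}^{n+1}$. Since $\NC_n(1)\ge e^{2Np-C}$ by Lemma \ref{lem:Zn}, \eqref{eq:crude} follows.

For $|t|\le1$ write $e^{tY}=1+tY+t^2f$. Both $Y$ and $f$ satisfy the hypothesis of \eqref{eq:crude}. The operator $K_Y(q)$ is skew-adjoint, because $Y$ is odd under $x\mapsto-x$. By \eqref{eq:BZ} and Minkowski's inequality in $q$, we have $\NC_n(1+tY)^2\le\NC_n(1)^2+2t^2\NC_n(Y)^2$. So, whenever $|b|_2^2/n$ and $\sum_yF(b_y)$ are bounded by a constant,
\begin{equation}\label{eq:fine}
\NC_n(e^{tY})\le(1+Ct^2)\,\NC_n(1),\qquad|t|\le1 .
\end{equation}

The torus is covered by $8r$ translates of $\Omega:=\{x\text{ odd}\}\times\mathcal J$, and the increments are translation invariant under $\mu_n$.

In case (G), Theorem \ref{thm:F} yields $\NC_n(e^Y)\le e^{C|b|_2^2}\NC_n(1)$ for every $b$. Indeed, use \eqref{eq:crude} if $|b|_2\ge1$, and otherwise use \eqref{eq:fine} for $b/|b|_2$ with $t=|b|_2$. By \eqref{eq:holder} the claim holds for $a$ supported on $\Omega$. H\"older's inequality extends it to all $a$.

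In case (B), put $\tau^2:=n^{-1}(\theta+n^{-1/2})^{-\gamma/20}\le n^{-1/2}$. Then $F(\tau)\le C/n$ by Theorem \ref{thm:F}. If $|a_z|\le1$ and $a$ is supported on $\Omega$, then \eqref{eq:holder} and \eqref{eq:fine} give $\E e^{t\tau X(a)}\le e^{Cnt^2}$ for $|t|\le1$. Hence $\E X(a)^2\le Cn/\tau^2$. By the triangle inequality this holds for all $a$ with $|a_z|\le1$. The matrix $\E(X_zX_{z'})$ is diagonalized by the characters of the torus, so its eigenvalues are at most $C(\theta+n^{-1/2})^{\gamma/20}$. They are also at most $N^2\E X^2\le Cn^2\theta$. Use the first bound if $\theta\ge n^{-4}$ and the second otherwise.
\end{proof}

\subsection{A single increment}
Here we assume only \eqref{eq:U}. If $|\eta_e|\ge3t$, then each of the two unit squares containing $e$ has two edges with increments of size at least $t$. The reflected copies of two edges of a unit square form either all edges in one direction, or a connected graph on $\frac34N^2$ vertices. In both cases they contain a forest with at least $\frac23N^2$ edges. So \eqref{eq:toruschess}, the tree bound and Lemma \ref{lem:Zn} give
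\begin{equation}\label{eq:edge}
\mu_n(|\eta_e|\ge3t)\le C\Big(\int_{|x|\ge t}w(x)dx\Big)^{4/3}.
\end{equation}
If $\int x^2w(x)dx<\infty$ then the right-hand side is at most $Ct^{-8/3}$, and \eqref{eq:nec} follows. In particular \eqref{eq:nec} holds in both parts of Theorem \ref{thm:main}.

\subsection{Gaussian tails}
Put $\partial_i\psi(z):=\psi_{z+e_i}-\psi_{z-e_i}$. On the sites with both coordinates even, $-\partial_1^2-\partial_2^2$ is the Laplacian of a torus of side $n$. Given $v\ne0$, choose such a site $v'$ within distance $2$ of $v$. Solve $-(\partial_1^2+\partial_2^2)G=1_{v'}-1_0$ on these sites, extend $G$ by zero, and put $a^i:=\partial_iG$. Then, for every function $\psi$,
\begin{equation}\label{eq:flow}
\psi_{v'}-\psi_0=\langle a^1,\partial_1\psi\rangle+\langle a^2,\partial_2\psi\rangle,\qquad|a^1|_2^2+|a^2|_2^2\le C\log(1+\|v\|_1).
\end{equation}
The inequality is the standard bound on effective resistance in the two-dimensional torus.

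Case (G) of Proposition \ref{prop:torus}, with the symmetry between the coordinates, is \eqref{eq:GD}. Combining it with \eqref{eq:flow} for $\psi=\varphi$, and with \eqref{eq:edge} for the difference $\varphi_v-\varphi_{v'}$, gives the tail bound. A union bound over the $N^2$ vertices gives the bound on the maximum. This proves part (b).

\subsection{The variance bound}
Let $\psi^1_z$ and $\psi^2_z$ be the medians of $\varphi$ over the segments $z+\{0\}\times[-r,r]$ and $z+[-r,r]\times\{0\}$ respectively. We first show that differences of nearby medians have light tails when $r$ is large.

Suppose that the medians over two such segments in $[-r,r]^2$ differ by at least $t$. Then the heights in $[-r,r]^2$ have a gap of length at least $t/(2r+1)^2$, with at least $r+1$ sites on each side of it. At least $\sqrt r$ edges of the square join the two classes of sites. Indeed, otherwise fewer than $\sqrt r$ rows and fewer than $\sqrt r$ columns meet both classes. All other rows and columns then lie in one class, which leaves fewer than $r$ sites for the other. By Lemma \ref{lem:large} and a union bound, the event in question has norm $\|\cdot\|$ at most $Ct^{-c_0\sqrt r}$. For $n>r$ the same bound holds for its $\mu_n$-probability.

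Fix $r$ with $c_0\sqrt r\ge640/\gamma$. We may assume that $n>r$, since otherwise (a) follows from \eqref{eq:nec} and the triangle inequality. By the previous paragraph, $\E(\psi^1_0-\psi^2_0)^2\le C$. Decompose $\psi^1_{e_1}-\psi^1_0=\sum_{j\ge0}2^ju_j$ according to whether its absolute value lies in $[0,1]$ or in $(2^{j-1},2^j]$ with $j\ge1$. Each $u_j$ falls under case (B), with $\theta\le C2^{-640j/\gamma}$. The corresponding functions $X$, multiplied by $2^j$, sum to $\partial_1\psi^1(0)$. So Proposition \ref{prop:torus} gives, for every $a$,
\[
\|\langle a,\partial_1\psi^1\rangle\|_{L^2}\le C\sum_{j\ge0}2^j2^{-2j}|a|_2\le C|a|_2 .
\]
By symmetry the same holds for $\partial_2\psi^2$. Now \eqref{eq:flow} and summation by parts give
\[
\psi^1_{v'}-\psi^1_0=\langle a^1,\partial_1\psi^1\rangle+\langle a^2,\partial_2\psi^2\rangle-\langle\partial_2^2G,\psi^1-\psi^2\rangle .
\]
The first two terms have second moment at most $C\log(1+\|v\|_1)$. The Fourier transform of $\partial_2^2G$ is bounded by $2$, by the equation for $G$. Since $\psi^1-\psi^2$ is a stationary field, the third term has second moment at most $4\E(\psi^1_0-\psi^2_0)^2\le C$. Finally, $\varphi_v$ differs from $\psi^1_{v'}-\psi^1_0$ by at most the sum of $|\eta_e|$ over $4r+2$ fixed edges. This sum has bounded second moment by \eqref{eq:nec}. This proves part (a).\qed

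\section{Discussion and open questions}\label{sec:open}

We have shown that on the two-dimensional torus the logarithmic variance bound can fail only if it already fails for a single increment. The constants are not explicit, and the following questions remain.

\textbf{Boundary conditions.} Theorems \ref{thm:decay} and \ref{thm:F} concern the infinite system, but Section \ref{sec:transfer} uses periodicity and an even side length. Does Theorem \ref{thm:main} hold in a box with zero boundary values, say when $U$ is bounded near the origin?

\textbf{Direction-dependent potentials.} Lemma \ref{lem:triangle} requires the same potential on horizontal and vertical edges. We do not know whether the variance bound survives without this symmetry.

\textbf{Higher dimensions.} In dimension $d\ge3$ the sums of Section \ref{sec:lines} run over pieces of hyperplanes. The error term $b^{-\gamma}$ in \eqref{eq:odd} would then be multiplied by $\ell^{d-2}$, so a small exponent $\gamma$ no longer suffices. It would be interesting to find the best exponent in Theorem \ref{thm:decay} and in its higher-dimensional analogues.

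\end{document}
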